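\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[top=30mm,bottom=30mm,left=27mm,right=27mm]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\del}[1]{#1^{*r}_{\Delta}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\title{Projections and multiple points of simplicial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finite set $A\subseteq\ZZ^n$ spans a simplicial complex, and $A$ is a weak antichain exactly when one particular map of this complex to $\RR^{2n-2}$ keeps disjoint top-dimensional faces apart. Engel, Mitsis, Pelekis and Reiher showed that the complex then has at most as many top-dimensional faces as faces of codimension one. We prove an inequality of this kind for all continuous maps and all prime power multiplicities $r$. If $(r-1)m\leq rk$ and a complex has more than $(2r-1)(k+1)$ times as many $k$-faces as $(k-1)$-faces, then every continuous map from it to $\RR^m$ sends $r$ pairwise disjoint $k$-faces through a common point. Thus the generalised van Kampen--Flores theorem holds for every complex of large enough constant average degree. In particular, the largest number of faces of an $N$-vertex complex that maps to $\RR^m$ with no $r$-fold Tverberg point is $\Theta(N^{\lceil (r-1)m/r\rceil})$. We also obtain a sharp crossing lemma for $r$-fold points, and an extension to maps into manifolds.
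\end{abstract}

\section{Introduction}

A \textit{weak antichain} is a set $A\subseteq\ZZ^n$ in which no element is strictly smaller than another in every coordinate. Write $\pi_i:\ZZ^n\to\ZZ^{n-1}$ for the map deleting coordinate $i$. Our starting point is the following projection inequality.

\begin{theorem}[Engel, Mitsis, Pelekis and Reiher \cite{EMPR}]\label{theorem_EMPR}
Every finite weak antichain $A\subseteq\ZZ^n$ satisfies $|A|\leq\sum_{i=1}^n|\pi_i(A)|$.
\end{theorem}

Janzer \cite{Janzer} determined the least possible difference between the two sides for each value of $|A|$, and Dong and Mu \cite{DongMu} extended the continuous form of the inequality to orders defined by cones.

Theorem \ref{theorem_EMPR} can be read as a statement about crossings. For a finite simplicial complex $K$, let $f_j=f_j(K)$ be its number of $j$-dimensional faces. Given $A\subseteq\ZZ^n$, let $K(A)$ be the complex whose maximal faces are the sets $\{(1,x_1),\dots,(n,x_n)\}$ with $x\in A$. It has $f_{n-1}=|A|$ and $f_{n-2}=\sum_i|\pi_i(A)|$. Place its vertices on the moment curve in $\RR^{2n-2}$ in lexicographic order. Two disjoint maximal faces then intersect if and only if their vertices alternate along the curve, that is, if and only if one of the corresponding elements of $A$ is strictly smaller than the other in every coordinate. So Theorem \ref{theorem_EMPR} says that if this drawing has no crossings, then $f_{n-1}\leq f_{n-2}$.

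It is natural to allow arbitrary drawings, and points of higher multiplicity. Let $k,m\geq1$ and $r\geq2$, let $K$ have dimension at most $k$, and let $g$ be a continuous map defined on $K$. An \textit{$r$-fold crossing} of $g$ is a set of $r$ pairwise disjoint $k$-faces whose images have a common point.

\begin{question}\label{question_main}
For which $k$, $m$ and $r$ is there a constant $C$ such that $f_k\leq Cf_{k-1}$ whenever $K$ has a continuous map to $\RR^m$ with no $r$-fold crossing?
\end{question}

We need $(r-1)m\leq rk$, as otherwise a generic linear map has no $r$-fold crossing. There is also an arithmetic obstacle. If $r$ is not a prime power, $k=(r-1)c$ and $m=rc$ with $c\geq3$, then by results of \"Ozaydin \cite{Ozaydin} and Mabillard and Wagner \cite{MW} every $k$-dimensional complex has a map to $\RR^m$ with no $r$-fold crossing.

Suppose then that $r$ is a prime power and $(r-1)m\leq rk$. The generalised van Kampen--Flores theorem of Sarkaria \cite{Sarkaria} and Volovikov \cite{Volovikov} gives an $r$-fold crossing when $K$ is the $k$-skeleton of a large simplex. Its coloured version, due to Vre\'cica and \v{Z}ivaljevi\'c \cite{VZ}, does the same for the complete $(k+1)$-partite complex with parts of size $2r-1$. Together with a theorem of Erd\H{o}s \cite{Erdos}, this shows that a complex on $N$ vertices with no $r$-fold crossing has $f_k=O(N^{k+1-1/(2r-1)^k})$. A positive answer to Question \ref{question_main} would give $f_k=O(N^k)$. Wagner \cite{Wagner} obtained bounds of this order for random complexes, using homological minors.

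The two ends of the range are familiar. The case $r=2$, $m=2k$ is a problem of Gr\"unbaum \cite{Grunbaum}, and Adiprasito \cite{Adiprasito} proved the sharp bound $f_k\leq(k+2)f_{k-1}$ for piecewise linear embeddings. For $m=k$ and linear maps, the bound $O(N^k)$ was conjectured by Dey and Pach \cite{DeyPach}, who proved it for $r=2$; Suk \cite{Suk} proved it for $k=2$ and $r=3$. Our main interest is in the range between, where $r\geq3$ and $m>k$. Here we know of no case in which the bound $O(N^k)$ had been established, even for linear maps. We answer Question \ref{question_main} for all prime powers.

\begin{theorem}\label{theorem_main}
Let $r$ be a prime power and let $(r-1)m\leq rk$. If $K$ has a continuous map to $\RR^m$ with no $r$-fold crossing, then
$$f_k\leq(2r-1)(k+1)f_{k-1}.$$
If moreover $K=K(A)$ with $A\subseteq\ZZ^{k+1}$, then
$$|A|\leq(2r-1)\sum_{i=1}^{k+1}|\pi_i(A)|.$$
\end{theorem}

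For example, if a family of triangles in $\RR^3$, flat or curved, has no three vertex-disjoint members with a common point, then it has at most $15$ times as many triangles as edges. We do not determine the best constants, and for piecewise linear embeddings Adiprasito's constant is smaller than ours. However, the sets $A=[r-1]\times[N]^k$ show that $2r-1$ cannot be replaced by anything less than $r-1$.

Theorem \ref{theorem_main} has the following two consequences, both sharp up to constant factors. The first extends the asymptotic form of the upper bound theorem to higher multiplicities.

\begin{theorem}\label{theorem_faces}
Fix $m\geq1$ and a prime power $r$. Consider the complexes on $N$ vertices, of any dimension, that have a continuous map to $\RR^m$ under which no $r$ pairwise disjoint faces have a common point. The largest number of faces of such a complex is $\Theta(N^{\lceil(r-1)m/r\rceil})$.
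\end{theorem}

\begin{theorem}\label{theorem_crossing}
Let $r$ be a prime power, let $(r-1)m\leq rk$ and put $T=(2r-1)(k+1)$. If $f_k\geq2Tf_{k-1}>0$, then the number of $r$-fold crossings of any continuous map from $K$ to $\RR^m$ is at least
$$\frac{f_k}{2}\left(\frac{f_k}{2Tf_{k-1}}\right)^{(r-1)(k+1)}.$$
\end{theorem}

We may also replace $\RR^m$ by a manifold, at the cost of a term that depends on a single Betti number.

\begin{theorem}\label{theorem_manifold}
Let $r$ be a power of a prime $p$, let $(r-1)m\leq rk$ and put $T=(2r-1)(k+1)$. Let $M$ be a smooth $m$-manifold without boundary, and let $\beta=\dim H_k(M;\FF_p)$. If $K$ has a continuous map to $M$ with no $r$-fold crossing, then
$$f_k\leq Tf_{k-1}+\binom{T}{k+1}\beta.$$
\end{theorem}

When $K$ is the $k$-skeleton of a simplex with $N$ vertices, this gives $N=O(1+\beta^{1/(k+1)})$ for fixed $k$ and $r$. For general $r$, Goaoc, Mabillard, Pat\'ak, Pat\'akov\'a, Tancer and Wagner \cite{GMPPTW} had proved a bound on $N$ that is linear in $\beta$.

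\medskip

The argument runs as follows. If $f_k$ is large compared with $f_{k-1}$, then a dimension count gives a weighting of the $k$-faces that satisfies a system of generic linear equations. We differentiate this weighting with respect to the coefficients of the equations. The derivatives fit together like the faces of a complete partite complex, except that their supports overlap. Multiplying by a determinant removes the overlaps. The outcome is an equivariant chain map from the deleted join of the complete partite complex to the deleted join of $K$ (Lemma \ref{lemma_transfer}). This map exists for every $r$ and in every positive characteristic, and it lets us run the usual equivariant argument as if $K$ contained the complete partite complex. We treat $\RR^m$ first, since the proof for manifolds builds on that case.

Several ingredients come from earlier work. The weightings are stresses in the sense of Lee \cite{Lee} and of Kalai, Nevo and Novik \cite{KNN}. The idea of using generic linear forms to compare the deleted join of a complex with that of a standard one goes back to Sarkaria \cite{SarkariaShifting}. Differentiation with respect to generic parameters was used by Papadakis and Petrotou \cite{PP} in their work on the $g$-conjecture. The topological step is that of the coloured Tverberg theorem \cite{VZ}. What is new is the construction of the chain map.

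\section{Differentiating a stress}

Fix a prime $p$, an integer $t\geq1$, and a complex $K$ of dimension $k$ with vertex set $V$. Write $n=k+1$. To deal with both parts of Theorem \ref{theorem_main} together, we choose sets $V_1,\dots,V_n\subseteq V$ and a number $\ell$ in one of two ways.
\begin{itemize}
\item For a general complex, take $V_i=V$ for all $i$, and $\ell=nf_{k-1}$.
\item For $K=K(A)$, we may instead take $V_i$ to be the set of vertices of the form $(i,x)$, and $\ell=\sum_i|\pi_i(A)|$.
\end{itemize}
In both cases, the vertices of any $k$-face can be listed as $o_1,\dots,o_n$ with $o_i\in V_i$. Also, there are at most $\ell$ pairs $(\rho,i)$ such that $\rho$ is a $(k-1)$-face and $\rho\cup\{v\}$ is a $k$-face for some $v\in V_i$.

Let $B=[n]\times[t]$, and call $i$ the \textit{colour} of the index $(i,j)$. For each $b\in B$ of colour $i$ and each $v\in V_i$, take an indeterminate $h_b(v)$, and put $h_b(v)=0$ for $v\notin V_i$. Let $\FF$ be the field of rational functions over $\FF_p$ in these indeterminates. From now on, all vector spaces, chains and cohomology groups are over $\FF$.

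A \textit{weighting} of $K$ is a function from the subsets of $V$ to $\FF$ that vanishes on non-faces. For a weighting $\mu$ and a function $u:V\to\FF$, define a new weighting $\iota_u\mu$ by
$$(\iota_u\mu)(\rho)=\sum_{v\in V\setminus\rho}u(v)\,\mu(\rho\cup\{v\}).$$
Any two operators of the form $\iota_u$ commute. We abbreviate $\iota_{h_b}$ to $\iota_b$. A \textit{stress} is a weighting $\omega$ that is supported on the $k$-faces and satisfies $\iota_b\omega=0$ for all $b\in B$. At most $t\ell$ of these linear equations are non-trivial, so
\begin{equation}\label{equation_count}
\text{the space of stresses has dimension at least } f_k-t\ell.
\end{equation}

Now suppose that $\omega$ is a non-zero stress. Choose a face $\{o_1,\dots,o_n\}$ in its support, with $o_i\in V_i$, and rescale $\omega$ so that it takes the value $1$ on this face. We add one more index of each colour by setting $\bar B=[n]\times\{0,1,\dots,t\}$ and letting $h_{(i,0)}$ be the indicator function of $o_i$. (The extra indices will be needed as vertices only in Section \ref{section_manifold}.) For $b\in\bar B$ of colour $i$, define
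$$D_b=-\frac{\partial}{\partial h_b(o_i)}\quad\text{if }b\in B,\qquad\qquad D_b=\mathrm{id}\quad\text{if }b=(i,0).$$
These operators act on weightings by acting on each value, and they commute with one another.

Call a set $a\subseteq\bar B$ \textit{rainbow} if its elements have distinct colours, and write $I(a)$ for its set of colours. For each rainbow set $a$, define
$$\mu_a=\Bigl(\prod_{i\notin I(a)}\iota_{(i,0)}\Bigr)\Bigl(\prod_{b\in a}D_b\Bigr)\omega.$$
This is a weighting supported on the faces with $|a|$ vertices.

\begin{lemma}\label{lemma_weightings}
The weightings $\mu_a$ satisfy the following.
\begin{enumerate}[(i)]
\item $\mu_\emptyset(\emptyset)=1$.
\item If $b\in a$, then $\iota_b\mu_a=\mu_{a\setminus\{b\}}$.
\item If $b\in B\setminus a$, then $\iota_b\mu_a=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\mu_\emptyset(\emptyset)=\omega(\{o_1,\dots,o_n\})=1$, which is (i). If $b=(i,0)$, then (ii) is immediate from the definition.

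Now let $b\in B$ have colour $i$. The operator $\iota_b$ commutes with $D_{b'}$ for every $b'\neq b$, because $h_b$ does not involve the indeterminate used by $D_{b'}$. Since $\iota_b\omega=0$, this gives (iii). The product rule gives
$$\iota_bD_b=D_b\iota_b+\iota_{(i,0)},$$
so $\iota_bD_b\omega=\iota_{(i,0)}\omega$. As $\iota_{(i,0)}$ commutes with every $D_{b'}$, part (ii) follows.
\end{proof}

\section{The Euclidean result}\label{section_euclidean}

Recall that Theorem \ref{theorem_main} asks for an $r$-fold crossing whenever $f_k>(2r-1)\ell$. We first turn the weightings of Lemma \ref{lemma_weightings} into chains.

Write $C(K)$ for the augmented chain complex of $K$, graded by the number of vertices, so that $C_0(K)=\FF$ is spanned by the empty face. We regard an element of $C_s(K)$ as an alternating function on $V^s$ that vanishes unless its arguments form a face. The boundary is then
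$$(\partial z)(v_2,\dots,v_s)=\sum_{v\in V}z(v,v_2,\dots,v_s).$$
Call a chain map \textit{unital} if it is the identity in degree $0$. Given a weighting $\mu$ and functions $u_1,\dots,u_s:V\to\FF$, define a chain $\langle\mu;u_1,\dots,u_s\rangle\in C_s(K)$ by
$$\langle\mu;u_1,\dots,u_s\rangle(v_1,\dots,v_s)=\mu(\{v_1,\dots,v_s\})\det\bigl(u_l(v_j)\bigr)_{j,l=1}^s.$$

\begin{lemma}\label{lemma_boundary}
For any complex, any weighting $\mu$ and any functions $u_1,\dots,u_s$ on the vertices,
$$\partial\langle\mu;u_1,\dots,u_s\rangle=\sum_{l=1}^s(-1)^{l-1}\langle\iota_{u_l}\mu;u_1,\dots,u_{l-1},u_{l+1},\dots,u_s\rangle.$$
\end{lemma}

\begin{proof}
Evaluate the left-hand side at distinct vertices $v_2,\dots,v_s$. In the sum over $v$, the terms with $v\in\{v_2,\dots,v_s\}$ vanish. In each remaining term, expand the determinant along the row belonging to $v$. Summing over $v$ then gives the right-hand side.
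\end{proof}

The $r$-fold join $K^{*r}$ has vertex set $V\times[r]$, and its faces are the sets
$$\sigma^1\uplus\dots\uplus\sigma^r=\bigcup_{c=1}^r\sigma^c\times\{c\},$$
where the $\sigma^c$ are faces of $K$, possibly empty. The \textit{deleted join} $\del K$ is the subcomplex in which $\sigma^1,\dots,\sigma^r$ are required to be pairwise disjoint. The symmetric group $S_r$ acts on both complexes through the second coordinate. Let $L$ be the complex of rainbow subsets of $B$. This is the complete $n$-partite complex with parts of size $t$.

The next lemma is the main step of the paper.

\begin{lemma}\label{lemma_transfer}
If $K$ has a non-zero stress, and in particular if $f_k>t\ell$, then for every $r$ there is an $S_r$-equivariant unital chain map $\psi:C(\del L)\to C(\del K)$.
\end{lemma}

\begin{proof}
For $b\in B$, define a function $\tilde h_b$ on $V\times[r]$ by $\tilde h_b(v,c)=h_b(v)$. An oriented face of $\del L$ is a sequence $\tau=((b_1,c_1),\dots,(b_s,c_s))$ such that $b_1,\dots,b_s\in B$ are distinct and each set $a^c=\{b_j:c_j=c\}$ is rainbow. Define a weighting of $K^{*r}$ by
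$$\mu_\tau(\sigma^1\uplus\dots\uplus\sigma^r)=\prod_{c=1}^r\mu_{a^c}(\sigma^c),$$
and put
$$\psi(\tau)=\langle\mu_\tau;\tilde h_{b_1},\dots,\tilde h_{b_s}\rangle\in C_s(K^{*r}).$$
Reordering $\tau$ permutes the columns of the determinant, so $\psi$ is a well-defined linear map on oriented chains. It is equivariant because each $\tilde h_b$ is invariant, and it is unital by Lemma \ref{lemma_weightings}(i).

If a face of $K^{*r}$ contains both $(v,c)$ and $(v,c')$ with $c\neq c'$, then the determinant has two equal rows. Hence $\psi(\tau)$ is supported on the deleted join.

It remains to compute the boundary. For any $b\in B$ we have
$$(\iota_{\tilde h_b}\mu_\tau)(\sigma^1\uplus\dots\uplus\sigma^r)=\sum_{c=1}^r(\iota_b\mu_{a^c})(\sigma^c)\prod_{c'\neq c}\mu_{a^{c'}}(\sigma^{c'}).$$
The index $b_j$ lies in $a^c$ only for $c=c_j$. So parts (ii) and (iii) of Lemma \ref{lemma_weightings} give $\iota_{\tilde h_{b_j}}\mu_\tau=\mu_{\tau_j}$, where $\tau_j$ is $\tau$ with its $j$th term removed. By Lemma \ref{lemma_boundary}, applied in $K^{*r}$,
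$$\partial\psi(\tau)=\sum_{j=1}^s(-1)^{j-1}\psi(\tau_j)=\psi(\partial\tau).\qedhere$$
\end{proof}

For the rest of the paper, let $r=p^\alpha$ and $t=2r-1$, and assume that $(r-1)m\leq rk$. Identify $[r]$ with the group $G=(\ZZ/p\ZZ)^\alpha$, acting on itself by translation. Let $W$ be the representation of $G$ on the vectors in $\RR^r$ with sum zero.

We recall some standard facts about equivariant cohomology (see, for example, \cite{BZ}). Let $C$ be a complex of $\FF G$-modules in non-negative degrees with $C_0=\FF$, and let $C'$ be its part in positive degrees, with $C_s$ placed in dimension $s-1$. Write $H_G^*(C)$ for the cohomology of $\operatorname{Hom}_G(R\otimes C',\FF)$, where $R$ is a free resolution of the trivial module. When $C=C(Z)$ for a simplicial $G$-complex $Z$, this is the Borel cohomology $H_G^*(Z)$. The augmentation gives a map $H^*(G)\to H_G^*(C)$, and the maps induced by equivariant unital chain maps commute with it. We use the following.
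\begin{itemize}
\item If $C$ is exact, then $H^*(G)\to H_G^*(C)$ is an isomorphism. If $Z$ is $(j-1)$-connected, then $H^j(G)\to H_G^j(Z)$ is injective.
\item The Euler class $e\in H^{(m+1)(r-1)}(G)$ of $W^{\oplus(m+1)}$ is a non-zero element of the polynomial part of $H^*(G)$, and so it is not a zero divisor. Its image in $H_G^*(Z)$ vanishes if there is an equivariant map $Z\to W^{\oplus(m+1)}\setminus\{0\}$.
\end{itemize}
Our assumption on $m$ says exactly that $(m+1)(r-1)\leq rn-1$. Since $H^*(G)$ is non-zero in every non-negative degree, we can fix a class $\theta'$ such that
$$\theta=\theta'e\in H^{rn-1}(G)\quad\text{is non-zero}.$$

Let $Y$ be the subcomplex of $\del K$ generated by the faces $\sigma^1\uplus\dots\uplus\sigma^r$ in which every $\sigma^c$ is a $k$-face.

\begin{lemma}\label{lemma_cohomology}
The following hold.
\begin{enumerate}[(i)]
\item The image of $\theta$ in $H_G^{rn-1}(\del L)$ is non-zero.
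\item The restriction map $H_G^{rn-1}(\del K)\to H_G^{rn-1}(Y)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The complex $\del L$ is the join of $n$ copies of the $r\times(2r-1)$ chessboard complex, which is $(r-2)$-connected by a theorem of Bj\"orner, Lov\'asz, Vre\'cica and \v{Z}ivaljevi\'c \cite{BLVZ}. Hence $\del L$ is $(rn-2)$-connected.

(ii) The group $G$ acts freely on the non-empty faces of $\del K$, so both groups can be computed using invariant cochains. Every face of dimension $rn-1$ lies in $Y$. Suppose that an invariant cochain of this dimension is the coboundary, on $Y$, of an invariant cochain $\zeta$. Extending $\zeta$ by zero shows that it is a coboundary on $\del K$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_main}]
Suppose that $f_k>t\ell$ and that $g:K\to\RR^m$ has no $r$-fold crossing. Write a point of $Y$ as $\lambda_1x_1\oplus\dots\oplus\lambda_rx_r$, where $x_c\in K$, $\lambda_c\geq0$ and $\sum_c\lambda_c=1$. Send it to
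$$\bigl((\lambda_c,\lambda_cg(x_c))\bigr)_{c=1}^r\in(\RR^{m+1})^r,$$
and project orthogonally to the complement of the diagonal, which is $W^{\oplus(m+1)}$. The result is zero only if all the $\lambda_c$ equal $1/r$ and all the $g(x_c)$ coincide. By the definition of $Y$, this would give an $r$-fold crossing.

It follows that $e$, and hence $\theta$, has zero image in $H_G^*(Y)$. By Lemma \ref{lemma_cohomology}(ii), $\theta$ has zero image in $H_G^*(\del K)$. Pulling back along the chain map of Lemma \ref{lemma_transfer}, we find that it has zero image in $H_G^*(\del L)$, contradicting Lemma \ref{lemma_cohomology}(i).

So $f_k\leq(2r-1)\ell$. The two choices of $\ell$ give the two inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_faces}]
Put $k_0=\lceil(r-1)m/r\rceil$, and let $K$ be a complex as in the statement. By the topological Tverberg theorem for prime powers \cite{Ozaydin}, its dimension is less than $(r-1)(m+1)$. For $j<k_0$ we have $f_j\leq N^{k_0}$. For $j\geq k_0$, Theorem \ref{theorem_main} applied to the $j$-skeleton gives $f_j\leq(2r-1)(j+1)f_{j-1}$. Hence $K$ has $O(N^{k_0})$ faces.

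For the lower bound, take the complex of all sets of at most $k_0$ vertices, with a generic linear map. Any $r$ disjoint faces have codimensions summing to at least $r(m-k_0+1)>m$, so they have no common point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_crossing}]
We use the sampling argument from the standard proof of the crossing lemma for graphs. Let $x$ be the number of $r$-fold crossings. Deleting one $k$-face from each crossing and applying Theorem \ref{theorem_main} gives $x\geq f_k-Tf_{k-1}$. Apply this to the subcomplex induced by a random set of vertices, each kept independently with probability $q=2Tf_{k-1}/f_k\leq1$. Taking expectations,
$$q^{r(k+1)}x\geq q^{k+1}f_k-Tq^kf_{k-1}=\tfrac12q^{k+1}f_k,$$
which rearranges to the stated bound.
\end{proof}

To see that Theorem \ref{theorem_crossing} is sharp up to a constant factor, take disjoint copies of the $k$-skeleton of a simplex with $s$ vertices, and map them far apart. Then $f_k/f_{k-1}=(s-k)/(k+1)$, and there are at most $f_ks^{(r-1)(k+1)}$ crossings.

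\section{The manifold result}\label{section_manifold}

We now prove Theorem \ref{theorem_manifold}. We keep the notation of Section \ref{section_euclidean}, with $V_i=V$ for all $i$, so that $T=nt=|B|$ and $t\ell=Tf_{k-1}$. The plan is to factor $\psi$ through the $r$th tensor power of a small complex, and to choose the stress so that the homology of this small complex dies in $M$.

Let $\omega$ be a non-zero stress, and define the $\mu_a$ as before. Let $\EE$ be the algebra generated by commuting variables $y_b$ and exterior variables $\xi_b$, for $b\in\bar B$. Grade it by the degree in the $\xi_b$, and give it the differential
$$d=\sum_{b\in\bar B}\frac{\partial}{\partial y_b}\frac{\partial}{\partial\xi_b}.$$
Write $y_a=\prod_{b\in a}y_b$. Let $\NN$ be the subcomplex of $\EE$ spanned by the monomials $y_a\xi_{b_1}\cdots\xi_{b_s}$ such that $a$ is rainbow, $|a|=s$, and the symmetric difference of $a$ and $\{b_1,\dots,b_s\}$ is contained in $B$. Define
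$$\nu:\NN\to C(K),\qquad\nu(y_a\xi_{b_1}\cdots\xi_{b_s})=\langle\mu_a;h_{b_1},\dots,h_{b_s}\rangle.$$
By Lemmas \ref{lemma_weightings} and \ref{lemma_boundary}, $\nu$ is a unital chain map. We identify $C(K^{*r})$ with $C(K)^{\otimes r}$, where $S_r$ permutes the factors with the usual signs.

\begin{lemma}\label{lemma_factor}
There is an $S_r$-equivariant unital chain map $\psi_0:C(\del L)\to\NN^{\otimes r}$ such that $\psi=\nu^{\otimes r}\psi_0$.
\end{lemma}

\begin{proof}
Denote the variables in the $c$th factor of $\EE^{\otimes r}$ by $y_b^{(c)}$ and $\xi_b^{(c)}$. Send the oriented face $\tau=((b_1,c_1),\dots,(b_s,c_s))$ to
$$\prod_{j=1}^sy_{b_j}^{(c_j)}\bigl(\xi_{b_j}^{(1)}+\dots+\xi_{b_j}^{(r)}\bigr).$$
The differential of each factor is $1$. Different factors involve different indices $b_j$, so the differential of the product is given by the signed product rule. Hence this is an equivariant unital chain map to $\EE^{\otimes r}$.

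Now keep only the monomials in which, for every $c$, the degree in the $y_b^{(c)}$ equals the degree in the $\xi_b^{(c)}$. This projection commutes with the differential and with $S_r$, and the result $\psi_0(\tau)$ lies in $\NN^{\otimes r}$.

To compare with $\psi$, write $\tilde h_b=h_b^{(1)}+\dots+h_b^{(r)}$, where $h_b^{(c)}$ is the part of $\tilde h_b$ supported on $V\times\{c\}$. Expand $\psi(\tau)$ by multilinearity. A term vanishes unless, for every $c$, it uses exactly $|a^c|$ functions of the form $h_b^{(c)}$. Each remaining term has a block diagonal determinant after reordering, and is the image under $\nu^{\otimes r}$ of the corresponding monomial of $\psi_0(\tau)$.
\end{proof}

For $b_1,\dots,b_n\in B$, the chain $\langle\omega;h_{b_1},\dots,h_{b_n}\rangle$ is a cycle, by Lemma \ref{lemma_boundary}. Call these the \textit{basic cycles} of $\omega$. The operators $D_b$ act on chains by acting on each coefficient.

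\begin{lemma}\label{lemma_homology}
The complex $\NN$ has homology only in its top degree $n$. The cycles of degree $n$ are spanned by elements $z$ such that $\nu(z)$ is obtained from a basic cycle by applying a product of operators $D_b$.
\end{lemma}

\begin{proof}
For a monomial $y_a\xi_{b_1}\cdots\xi_{b_s}$ in $\NN$, put $P=a\setminus\{b_1,\dots,b_s\}$ and $Q=\{b_1,\dots,b_s\}\setminus a$. These are disjoint subsets of $B$ of equal size, and they are preserved by $d$. So $\NN$ is a direct sum of subcomplexes, one for each pair $(P,Q)$.

Fix such a pair, and let $\xi_Q$ be the product of the $\xi_b$ with $b\in Q$, in some order. For each colour $i\notin I(P)$, let $S_i$ be the set of indices in $\bar B\setminus Q$ of colour $i$. The corresponding summand is $y_P\xi_Q$ times the tensor product, over $i\notin I(P)$, of the two-term complexes
$$\operatorname{span}\{y_b\xi_b:b\in S_i\}\longrightarrow\FF,\qquad y_b\xi_b\mapsto1.$$
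Each $S_i$ contains $(i,0)$, so each of these maps is surjective. By the K\"unneth formula, the summand has homology only in degree $|Q|+n-|P|=n$, and its cycles of that degree are spanned by the elements
$$z=y_P\xi_Q\prod_{i\notin I(P)}\bigl(y_{b_i}\xi_{b_i}-y_{(i,0)}\xi_{(i,0)}\bigr),\qquad b_i\in S_i\cap B.$$

Take the basic cycle whose indices are the elements of $Q$ followed by the $b_i$. Apply to it the operators $D_b$ with $b\in P$ and the operators $D_{b_i}$. Those with $b\in P$ act only on $\omega$. By the product rule, each $D_{b_i}$ either acts on $\omega$ or replaces $h_{b_i}$ by $-h_{(i,0)}$. For a rainbow set $a$ using all $n$ colours we have $\mu_a=(\prod_{b\in a}D_b)\omega$, so the resulting sum is exactly $\nu(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_manifold}]
Suppose that $f_k>Tf_{k-1}+\binom Tn\beta$ and that $g:K\to M$ has no $r$-fold crossing. By compactness, every map sufficiently close to $g$ has none either. So we may assume that $g$ is a simplicial map from a subdivision of $K$ to a triangulation of $M$. Let $\phi:C(K)\to C(M)$ be the induced unital chain map. It is defined over $\FF_p$.

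Up to sign, a stress has at most $\binom Tn$ non-zero basic cycles. Requiring $\phi$ to send one of them to a boundary imposes at most $\beta$ linear conditions on the stress. By \eqref{equation_count}, we can therefore choose $\omega\neq0$ so that $\phi$ sends all of its basic cycles to boundaries.

The operators $D_b$ commute with $\phi$ and with $\partial$. So Lemma \ref{lemma_homology} shows that $\phi\nu$ sends every cycle of degree $n$ in $\NN$ to a boundary. Form a complex $\MM\supseteq\NN$ by adding, in degree $n+1$, a copy of the space of these cycles, with the identity as differential. Then $\MM$ is exact, and $\phi\nu$ extends to a unital chain map $\chi:\MM\to C(M)$. By Lemma \ref{lemma_factor},
\begin{equation}\label{equation_square}
\phi^{\otimes r}\psi=\chi^{\otimes r}\psi_0:C(\del L)\to C(M^{*r}).
\end{equation}

Next we define a cohomology class on $M^{*r}$. The diagonal $\delta=\{\frac1rx\oplus\dots\oplus\frac1rx:x\in M\}$ is closed in $M^{*r}$. It is a submanifold of the open subset on which all $r$ join coordinates are positive, and its normal bundle is $(TM\oplus\RR)\otimes W$. This bundle is equivariantly orientable over $\FF$: for $p=2$ this is automatic, and for odd $p$ the representation $W$ has an invariant complex structure. Let $U\in H_G^{(m+1)(r-1)}(M^{*r})$ be the image of its equivariant Thom class, and put $u=\theta'U\in H_G^{rn-1}(M^{*r})$. Then $u$ vanishes on every invariant subcomplex disjoint from $\delta$. Also, $U$ restricts to $e$ at each point of $\delta$, so $u$ restricts to $\theta$ on the simplex $\{x\}^{*r}$ for each vertex $x$ of $M$. We pull $u$ back along both sides of \eqref{equation_square}.

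Since $g$ has no $r$-fold crossing, the subcomplex $g^{*r}(Y)$ is disjoint from $\delta$. So the pullback of $u$ under $\phi^{\otimes r}$ vanishes on $Y$, and hence on $\del K$ by Lemma \ref{lemma_cohomology}(ii). Thus the left-hand side of \eqref{equation_square} pulls $u$ back to zero.

On the other hand, $\MM^{\otimes r}$ is exact, so the pullback of $u$ under $\chi^{\otimes r}$ is the image of some class $\theta_1\in H^{rn-1}(G)$. Let $\MM_0\subseteq\MM$ be the subcomplex spanned by $1$ and $y_{(1,0)}\xi_{(1,0)}$. The map $\nu$ sends the second of these to the vertex $o_1$, so $\chi^{\otimes r}$ identifies $\MM_0^{\otimes r}$ with the chain complex of the simplex $\{g(o_1)\}^{*r}$. Restricting to $\MM_0^{\otimes r}$ shows that $\theta_1=\theta$. Hence the right-hand side of \eqref{equation_square} pulls $u$ back to the image of $\theta$ in $H_G^{rn-1}(\del L)$. This is non-zero by Lemma \ref{lemma_cohomology}(i), a contradiction.
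\end{proof}

\end{document}
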